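# The joint spectrum determines an almost-toric system up to the order of its pinch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the semiclassical inverse spectral problem for four-dimensional integrable systems with connected fibres and non-degenerate, non-hyperbolic singularities. We assume no circle action and allow any number of pinch points on a focus-focus fibre. The joint spectrum determines the classical system up to the cyclic order of the pinch points on each fibre. Conversely, every reordering is realized by a quantum system with exactly the same joint spectrum. On cotangent bundles the system is therefore always determined. On compact manifolds there are arbitrarily large families of isospectral semitoric systems whose fibrations are not even diffeomorphic.

## 1. Introduction

### 1.1 Previous results

Does the joint spectrum of a quantum integrable system determine its classical limit?

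Charles, Pelayo and Vũ Ngọc [CPV] proved that it does for toric systems. Pelayo and Vũ Ngọc [PV] proved that it determines a neighbourhood of a focus-focus fibre with one pinch point. The best global result is due to Le Floch and Vũ Ngọc [LV], completing [LPV]: the spectrum modulo $O(\hbar^2)$ determines a *simple semitoric* system $(J,H)$. Here $J$ is proper, generates a circle action, and has at most one focus-focus point on each level set.

Fibres with several pinch points were classified by Pelayo and Tang [PT], and non-simple semitoric systems by Palmer, Pelayo and Tang [PPT]. Their spectral problem was left open. The authors of [PPT] ask whether such systems can be heard and, if not always, in which cases. Pelayo [Pe] asks whether there is an isospectral non-isomorphic pair, and [LV] considers this plausible. On the other hand, [SV] conjectures spectral determination for general systems with non-degenerate singularities.

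The earlier proofs extract the integral affine structure from the spectrum. Tang [Ta] showed that this structure no longer determines the system once a fibre has two pinch points.

### 1.2 Classical systems

An **almost-toric system** is a connected symplectic 4-manifold $M$ with a proper map $F:M\to\mathbb R^2$ such that:

- the components of $F$ Poisson commute and its fibres are connected;
- all critical points are non-degenerate and have no hyperbolic component;
- there are finitely many focus-focus points.

All semitoric systems are almost toric [V4], and so is the spherical pendulum. An **isomorphism** is a symplectomorphism $\varphi$ with $F'\circ\varphi=F$. This is stronger than the usual notion, which allows a diffeomorphism of the base.

We recall the structure of these systems [Du, MZ, Z1, VW, V3]. The image $B=F(M)$ is a closed domain with corners. Near a boundary value, $F$ is a toric moment map followed by a diffeomorphism. The interior of $B$ consists of regular values and a finite set $S$ of focus-focus values. Over the regular values, the covectors whose Hamiltonian flows are $2\pi$-periodic form the *period lattice* $\Lambda$.

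Let $c\in S$. The lattice has non-trivial monodromy around $c$. Its single-valued sections near $c$ form a group $\mathbb Z\,dI$, where $I$ is smooth and $I(c)=0$. Fix the sign of $I$. The fibre $F^{-1}(c)$ consists of pinch points $m_j$ and cylindrical orbits $O_j$, indexed by $j\in\mathbb Z/k$, where $k=k_c$. Near this fibre, $I\circ F$ generates a circle action that is free away from the $m_j$.

By Eliasson's theorem there are canonical coordinates $(u,v)\in\mathbb R^2\times\mathbb R^2$ at $m_j$ with
$$z_j\circ F=q:=(u_1v_2-u_2v_1,\ u\cdot v),$$
where $z_j$ is an orientation-preserving local diffeomorphism with first component $I$. The Taylor series $[z_j]$ at $c$ does not depend on the coordinates. We call it the **Eliasson series** of $m_j$.

Number the points so that $O_j$ leaves $m_j$ along $\{v=0\}$ and reaches $m_{j+1}$ along $\{u=0\}$. The **necklace** at $c$ is the sequence $([z_1],\dots,[z_k])$ up to rotation.

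**Definition.** $F'$ is a **rearrangement** of $F$ if it has the same $B$, $S$ and $\Lambda$, and if at each $c\in S$ it has the same Eliasson series, with multiplicities, in any order.

### 1.3 Results

A **quantum system** is a pair $P=(P_1,P_2)$ of strongly commuting self-adjoint semiclassical operators, whose symbols have expansions in powers of $\hbar$. They are of one of two kinds:

- Berezin–Toeplitz operators on $H^0(M,L^{1/\hbar})$, with $M$ compact, Kähler and prequantized by $L$;
- pseudodifferential operators on $\mathbb R^2$ or on a closed surface, with the usual ellipticity at infinity.

As usual, these classes include $O(\hbar^\infty)$ remainders. The *symbol* of $P$ is its joint principal symbol, and $\Sigma$ is its joint spectrum.

Two quantum systems, defined for the same values of $\hbar$, are **isospectral** if every point of either spectrum is within $O(\hbar^\infty)$ of the other spectrum, uniformly on compact subsets of $\mathbb R^2$. Multiplicities are not part of this hypothesis.

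**Theorem 1.** *Let $P$ be a quantum system with almost-toric symbol $F$, and let $F'$ be an almost-toric system. The following are equivalent.*

1. *$F'$ is isomorphic to the symbol of a quantum system isospectral to $P$.*
2. *$F'$ is a rearrangement of $F$.*
3. *There are unitary operators $W_\hbar$ such that $W_\hbar PW_\hbar^*$ is a quantum system whose symbol is isomorphic to $F'$.*

In (3) the joint spectra are exactly equal, with multiplicities, for every $\hbar$.

**Corollary 2.** *At most $\prod_{c\in S}(k_c-1)!$ isomorphism classes of almost-toric systems share the spectrum of $P$. The spectrum determines $F$ among almost-toric systems if and only if, at each $c\in S$, at least $k_c-1$ of the Eliasson series coincide.*

*This holds whenever all $k_c\le2$. In particular it always holds on cotangent bundles, on $\mathbb{CP}^2$ and on $S^2\times S^2$.*

**Corollary 3.** *For every $k\ge3$ there are $(k-1)!$ quantum semitoric systems on one compact Kähler surface, with identical joint spectra for all $\hbar$, whose symbols are pairwise non-isomorphic as semitoric systems. Among them are $(k-1)!/2$ whose symbols are pairwise inequivalent under arbitrary diffeomorphisms of source and target.*

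These corollaries answer the questions of [PPT] and [Pe]. Corollary 3 also shows that spectral determination fails for general non-degenerate systems. Note that we use the spectrum modulo $O(\hbar^\infty)$, whereas $O(\hbar^2)$ suffices in the simple semitoric case [LV].

The implication (3)⇒(1) is trivial. For (1)⇒(2), proved in §4, we extract from the spectrum a family of formal complex "resonances" for each pinch point, and then separate these families. For (2)⇒(3), proved in §§5–6, we permute the local normal forms by a surgery. The quantization condition contains one scalar factor for each pinch point, so it does not see their order.

## 2. Standard tools

Families of vectors are always polynomially bounded in $1/\hbar$. Statements about families hold along any sequence $\hbar\to0$, so uniform estimates follow by extracting subsequences. A *solution* is a microlocal solution of $(P-\lambda)\psi=O(\hbar^\infty)$, where $\lambda=\lambda_\hbar\to c$. Its microsupport lies in $F^{-1}(c)$.

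A **phase factor** is a function
$$w(\lambda)=C(\hbar)\,a(\lambda;\hbar)\,e^{i\Phi(\lambda)/\hbar},$$
where $C(\hbar)\neq0$, the phase $\Phi$ is smooth and real, and $a\sim\sum\hbar^la_l$ with $a_0$ nowhere zero.

We use the following known facts. See [Zw, Cb, V1] for pseudodifferential operators and [C1, C2, LF] for Toeplitz operators.

**(S1) Calculus.** For $f\in C_c^\infty(\mathbb R^2)$, the operator $f(P)$ is semiclassical and microsupported in $F^{-1}(\operatorname{supp}f)$. Its full symbol is $\sum_l\hbar^l\sum_\alpha a_{l,\alpha}\,(\partial^\alpha f)\circ F$. The inner sums are finite, and the $a_{l,\alpha}$ depend locally on the full symbol of $P$.

The trace of a compactly microsupported operator is $(2\pi\hbar)^{-2}$ times the integral of its full symbol against a series of smooth densities, beginning with Liouville measure. Egorov's theorem holds.

**(S2) Charts.** A small Darboux chart is quantized by a microlocally unitary Fourier integral operator $U$ with values in $L^2(\mathbb R^2)$. It identifies the calculus locally with the pseudodifferential calculus.

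**(S3) Regular points.** At a regular point of $F$ there is a chart with $UPU^*=\hbar D_u$, where $D=-i\partial$. The local solutions are the multiples of $U^*e^{i\lambda\cdot u/\hbar}$. Hence solutions continue uniquely along paths of regular points in a fibre. Elliptic WKB families of solutions, smooth in $\lambda$, continue to such families, and any two differ by a phase factor.

**(S4) Regular Bohr–Sommerfeld rules.** Near a regular value, the eigenvalues counted with multiplicity are, modulo $O(\hbar^\infty)$, the solutions of $\mathcal A(\lambda;\hbar)\in\hbar\mathbb Z^2$. Here $\mathcal A\sim\sum\hbar^l\mathcal A_l$ is real, and the components of $d\mathcal A_0$ form a basis of $\Lambda$.

**(S5) Focus-focus normal form.** In polar coordinates $u=re^{i\vartheta}$, the Weyl quantization of $q$ is
$$\hat q=\big(-i\hbar\partial_\vartheta,\ -i\hbar(r\partial_r+1)\big).$$
There is a chart $U_j$ at $m_j$ such that, microlocally on a ball about $0$,
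$$U_jPU_j^*=G_j(\hat q;\hbar),\qquad G_j\sim z_j^{-1}+\hbar G_{j,1}+\cdots\ \text{ real}.$$
Functions of $\hat q$ are understood at the level of symbols, as in (S1).

Indeed, [V2] provides $U_j$ such that $U_jPU_j^*$ commutes with $\hat q$. A function on a ball that Poisson commutes with $q$ is a smooth function of $q$, so induction on powers of $\hbar$ gives the stated form. By (S2), this also applies to Toeplitz operators.

Put $\zeta_j(\lambda)=G_j(\cdot\,;\hbar)^{-1}(\lambda)$. In the chart, the equation for solutions becomes $(\hat q-\zeta_j(\lambda))U_j\psi=O(\hbar^\infty)$.

**(S6) Subprincipal symbols** [C3]. Commuting Toeplitz operators with principal symbols $J,H$ and normalized subprincipal symbols $J_1,H_1$ satisfy
$$\{J,H_1\}+\{J_1,H\}=\Omega(X_J,X_H),$$
where $\Omega$ is a constant multiple of the Ricci form. In a chart (S2), $J_1$ differs from the Weyl subprincipal symbol by the derivative of $J$ along a vector field. The two therefore agree at critical points of $J$.

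## 3. Two lemmas on eigenvalues

**Lemma 4.**

(a) *A solution on $F^{-1}(c)$, with $c\in\operatorname{int}B$, that vanishes microlocally at one regular point of the fibre vanishes on the whole fibre.*

(b) *For each compact subset of $\operatorname{int}B$ there is an $N$ such that, for small $\hbar$, the eigenvalues in it are simple and at distance at least $\hbar^N$ from all other eigenvalues.*

*Proof.* (a) By (S3), it suffices to show that a solution $\psi$ vanishing on $O_j$ also vanishes near $m_j$. It then vanishes on $O_{j-1}$, and we go around the fibre.

Let $\phi$ be $U_j\psi$ cut off microlocally to a small ball. Write $\zeta_j(\lambda)=(\zeta^1,\zeta^2)$ and $g=(\hat q_2-\zeta^2)\phi$. The microsupport of $\phi$ lies in $\{u=0\}$, and that of $g$ in a compact subset of $\{u=0,\ v\ne0\}$. So the semiclassical Fourier transform $\hat g$ is $O(\hbar^\infty)$ uniformly on a disc $\rho=|v|<\delta$. The equation reads
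$$i\hbar\,\partial_\rho\big(\rho^{1+i\zeta^2/\hbar}\hat\phi\big)=\rho^{i\zeta^2/\hbar}\hat g .$$
Since $\hat\phi$ is smooth and $\zeta^2$ is real, integration from $\rho=0$ gives $|\hat\phi|\le\hbar^{-1}\sup_{\rho<\delta}|\hat g|$ on the disc.

(b) Otherwise, along some sequence, there are two orthonormal eigenvectors whose eigenvalues differ by $O(\hbar^\infty)$ and converge to some $c\in\operatorname{int}B$. By (S3), a unit linear combination vanishes at a regular point of $F^{-1}(c)$. By (a) it is $O(\hbar^\infty)$, a contradiction. ∎

Extracting subsequences in (a) also shows that a normalized eigenvector has microlocal size at least $\hbar^N$, for some $N$, at each regular point of its fibre.

The first assertion of the next lemma is the lattice argument of [PV].

**Lemma 5.** *Let $w$ be a phase factor on a connected open set $V$ of regular values. Suppose $w=1+O(\hbar^\infty)$ on $\Sigma$, locally uniformly in $V$. Then $d\Phi/2\pi$ is a section of $\Lambda$. If $\Phi$ is constant, then all the $a_l$ are constant and $w=1+O(\hbar^\infty)$ on $V$.*

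*Proof.* Let $c\in V$ and $n\in\mathbb Z^2$. By (S4) there are eigenvalues $\lambda\to c$ and $\lambda'=\lambda+\hbar\,d\mathcal A_0(c)^{-1}n+o(\hbar)$. The limit of $w(\lambda')/w(\lambda)$ gives $d\Phi(d\mathcal A_0^{-1}n)\in2\pi\mathbb Z$ at $c$.

Suppose $\Phi$ is constant, and take eigenvalues $\lambda\to c$ and $\lambda'\to c'$, for any $c,c'\in V$. Then $a(\lambda;\hbar)-a(\lambda';\hbar)=O(\hbar^\infty)$. By induction on $l$, each $a_l$ is constant. ∎

## 4. What the spectrum determines: (1)⇒(2)

Let $P$ and $P'$ be isospectral, with almost-toric symbols.

By (S1) and (S4), $B$ is the set of limits of eigenvalues, so $B=B'$. Apply Lemma 5 to the components of $\exp(2\pi i\mathcal A'/\hbar)$. This gives $\Lambda'\subset\Lambda$ away from $S\cup S'$, and equality follows by symmetry. Monodromy then gives $S=S'$.

By Lemma 4(b), the eigenvalues of the two systems correspond one-to-one on compact subsets of $\operatorname{int}B$. There are $O(\hbar^{-2})$ of them, so
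$$\operatorname{Tr}f(P)=\operatorname{Tr}f(P')+O(\hbar^\infty)\qquad\text{for } f\in C_c^\infty(\operatorname{int}B).\tag{4.1}$$

It remains to recover the Eliasson series at a point of $S$, which we take to be $0$. Write the Taylor series of $G_j$ as
$$G_j=A_jq+R_j(q;\hbar),\qquad R_j=\hbar b_j+\text{terms of degree}\ge2\text{ in }(q,\hbar).$$
By the normalization of $z_j$, we have $dI(0)A_j=(1,0)$. The second column of $A_j$ is $\alpha_j\mathbf e$, where $\alpha_j>0$ and $\mathbf e$ is a fixed vector spanning $\ker dI(0)$. The same holds for $P'$, with the same $\mathbf e$.

Let $\mathbb K=\{(n,m)\in\mathbb Z^2: m>|n|,\ m-n\text{ odd}\}$. Define the **resonances** of $m_j$ as the formal series
$$E_j(n,m)=\hbar^{-1}G_j(\hbar n,\,i\hbar m;\hbar)\in\mathbb C[[\hbar]]^2,\qquad(n,m)\in\mathbb K .$$

### 4.1 The traces determine the resonances

The idea of reading a normal form from the singularities of the density of states comes from [CG]. Exponential sums are used in a related way in [ISZ]. Here the contributions of several critical points are superposed.

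**Proposition 6.** *The multiset of all $E_j(n,m)$, for $1\le j\le k$ and $(n,m)\in\mathbb K$, is the same for $P$ and $P'$.*

*Proof.* Choose $\theta\in\mathbb R^2$ with $\theta\cdot\mathbf e>0$ such that $E\mapsto\theta\cdot E$ separates distinct resonances, those of both systems taken together. This excludes only countably many lines.

Let $\beta$ be a cutoff with small support, equal to $1$ near $0$. Put $f_r(\lambda)=\beta(\lambda)e^{ir\theta\cdot\lambda}$. For fixed $r>0$,
$$\operatorname{Tr}f_r(P)\sim\sum_l\hbar^{l-2}t_l(r),$$
and by (4.1) the functions $t_l$ are the same for $P'$.

By (S1), $t_l(r)$ is an oscillatory integral over $M$ with phase $\theta\cdot F$ and a compactly supported amplitude that is polynomial in $r$. The only critical points are the $m_j$. They are non-degenerate, with quadratic part $(A_j^T\theta)\cdot q$. So there are expansions $t_l(r)\sim\sum_{p\le p_l}t_{l,p}r^p$ as $r\to\infty$, which we now compute.

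*The model.* For $t\in\mathbb R^2$ put $\tau=t_2+it_1$, and regard $u$ as a complex number. Then
$$e^{it\cdot\hat q}\phi(u)=e^{\hbar t_2}\phi(e^{\hbar\tau}u).$$
The left symbol of this operator is $e^{\hbar t_2}e^{i\tilde t\cdot q}$, where $\tilde t_2+i\tilde t_1=(e^{\hbar\tau}-1)/\hbar$.

Let $\chi$ be a real cutoff equal to $1$ near $0\in\mathbb R^4$, and let $X$ be the adjoint of its left quantization. If an operator has left symbol $a$, its product with $X$ has trace $(2\pi\hbar)^{-2}\int a\chi$. Also
$$(2\pi)^{-2}\int\chi\,e^{it\cdot q}\,du\,dv=|t|^{-2}+O(|t|^{-\infty}),$$
with all derivatives. Hence
$$\operatorname{Tr}(e^{it\cdot\hat q}X)\equiv Z(\hbar t),\qquad Z(\sigma)=\frac{e^{\sigma_2}}{|e^{\sigma_2+i\sigma_1}-1|^2}=\frac1{2(\cosh\sigma_2-\cos\sigma_1)}.$$
Here $\equiv$ means that the coefficients of each power of $\hbar$ agree modulo $O(|t|^{-\infty})$, with all derivatives.

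*Stationary phase.* By (S5), the contribution of $m_j$ is that of $\operatorname{Tr}(e^{ir\theta\cdot G_j(\hat q;\hbar)}X)$. Its stationary phase expansion is obtained by keeping the quadratic phase, expanding $e^{ir\theta\cdot R_j}$ in Taylor series, and integrating term by term [Hö, Theorem 7.7.5]. Since $q^\alpha e^{it\cdot q}=D_t^\alpha e^{it\cdot q}$, we get the formal identity
$$\sum_{l,p}t_{l,p}\hbar^{l-2}r^p=\sum_j\Big[e^{ir\theta\cdot R_j(D_t;\hbar)}Z(\hbar t)\Big]_{t=rA_j^T\theta}.\tag{4.2}$$

Put $s=\hbar r$ and regroup by powers of $\hbar$ at fixed $s$. The right side becomes
$$\sum_{d\ge0}\hbar^d\Theta_d(s):=\sum_j\Big[e^{is\theta\cdot R_j(\hbar D;\hbar)/\hbar}Z\Big](sA_j^T\theta).$$
We have $R_j(\hbar D;\hbar)/\hbar=b_j+O(\hbar)$. So each $\Theta_d$ is a *finite* linear combination of functions $s^pe^{is\theta\cdot b_j}(D^\alpha Z)(sA_j^T\theta)$.

Since $(A_j^T\theta)_2=\alpha_j\,\theta\cdot\mathbf e>0$, the function $\Theta_d$ is analytic for $s>0$ and meromorphic at $0$. By (4.2), its Laurent series is $\sum_pt_{d+p+2,\,p}\,s^p$. Therefore $\Theta_d=\Theta_d'$ on all of $(0,\infty)$.

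*Large $s$.* For $\sigma_2>0$, the product of two geometric series gives
$$Z(\sigma)=\sum_{(n,m)\in\mathbb K}e^{in\sigma_1-m\sigma_2}.$$
Consequently
$$\sum_d\hbar^d\Theta_d(s)=\sum_{j,n,m}e^{is\,\theta\cdot E_j(n,m)},$$
with convergence in each order of $\hbar$.

Group the terms by the constant term $\mu$ of $\theta\cdot E$. Then $\Theta_d(s)=\sum_\mu p_{d,\mu}(s)e^{i\mu s}$, where the $p_{d,\mu}$ are polynomials. For any $C$, finitely many terms have $\operatorname{Im}\mu\le C$, and the others sum to $O(e^{-Cs})$ as $s\to\infty$. Such expansions are unique, so the $p_{d,\mu}$ are the same for both systems.

For each $\mu$ we thus know the finite sum $\sum e^{is(\theta\cdot E-\mu)}$ over the corresponding resonances. Its coefficients in $s$ give all power sums of the elements $\theta\cdot E-\mu$ of the integral domain $\mathbb C[[\hbar]]$. Newton's identities determine these elements with multiplicities. By the choice of $\theta$, they determine the $E$. ∎

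### 4.2 Separating the pinch points

The resonance families of different pinch points can overlap, and one can even contain another. We separate them using the edge of the cone $\mathbb K$.

The *size* of a resonance is the norm of its constant term. For large $m$, the size of $E_j(n,m)$ is comparable to $m$. Call two multisets *almost equal* if their symmetric difference has $O(L)$ elements of size at most $L$. A single family has on the order of $L^2$ such elements.

**Lemma 7.** *If a union of families $E_j$ is almost equal to a union of families $E_i'$, then the corresponding multisets of Eliasson series are equal.*

*Proof.* We use induction on the number of families. If one side is empty, so is the other. Otherwise, by symmetry, assume that $\alpha_j$ is the smallest of the numbers $\alpha$ and $\alpha'$ that occur.

Suppose $E_j(n,m)=E'_i(n',m')$, and compare constant terms. Taking imaginary parts, and applying $dI(0)$, gives respectively
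$$\alpha_jm=\alpha_i'm',\qquad n'=n+\gamma_i,\quad\text{where }\gamma_i=dI(0)(b_j-b'_i).$$
Restrict to the sector $n<m<(1+\epsilon)n$, with $\epsilon$ small and $n$ large. If $\alpha'_i>\alpha_j$, then $m'<n'$, which is impossible in $\mathbb K$. So in this sector $\alpha_i'=\alpha_j$ and $m'=m$.

The sector contains on the order of $L^2$ points of $\mathbb K$ with $m\le L$, and all but $O(L)$ of them are matched. An algebraic curve contains only $O(L)$ such points. Hence, for some $i$, the identity
$$E_j(n,m)=E_i'(n+\gamma_i,m)$$
holds on a Zariski-dense set. Each coefficient in $\hbar$ is polynomial in $(n,m)$, so the identity holds everywhere. Thus
$$G_j(q_1,q_2;\hbar)=G'_i(q_1+\hbar\gamma_i,q_2;\hbar)$$
as formal series. Setting $\hbar=0$ gives $[z_j]=[z'_i]$.

Since $\gamma_i$ is an even integer, the families $E_j$ and $E'_i$ are almost equal. Remove them and apply the induction hypothesis. ∎

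Proposition 6 and Lemma 7 prove (1)⇒(2).

## 5. Classification

The local part of the next proposition is a version of [PT] over the identity of the base. The gluing follows [Du, LT, Z2]. We give a proof because we need exact equality of the maps $F$, without a global circle action.

**Proposition 8.** *Two almost-toric systems are isomorphic if and only if they have the same $B$, $S$, $\Lambda$ and necklaces.*

*Proof.* Necessity is clear. For sufficiency, number the pinch points so that $[z_j]=[z_j']$.

*Near a pinch point* (compare [V3]). We have $z_j'z_j^{-1}(q)=(q_1,q_2+f(q))$ with $f$ flat at $0$. Write $u=e^{t+i\vartheta}$. Then $\bar uv=q_2+iq_1$ and $\omega=dq_1\wedge d\vartheta+dq_2\wedge dt$. The map
$$q'=(q_1,q_2+f),\qquad t'=t/(1+\partial_2f),\qquad\vartheta'=\vartheta-t'\partial_1f$$
is symplectic for $u\neq0$. In the original coordinates it is
$$u'=u\,e^{a(q)\log|u|},\qquad v'=v\Big(1+\frac{f(q)}{q_2+iq_1}\Big)e^{-\overline{a(q)}\log|u|},$$
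where $a$ is flat. Since $|q|=|u||v|$, it extends smoothly across $u=0$. This gives a local isomorphism $\varphi_j$ from $m_j$ to $m'_j$ that respects the incoming and outgoing orbits.

*Near a focus-focus fibre.* Take a Lagrangian section through a point of $O_1$ near $m_1$. Since $\Lambda=\Lambda'$, there is a unique isomorphism $\varphi$ over a small punctured disc that agrees with $\varphi_1$ on this section. It commutes with the flows, so it extends smoothly across $O_1$ and maps $O_1$ to $O_1'$.

Suppose $\varphi$ extends across $O_j$ and maps it to $O'_j$. Take a Lagrangian section through a point of $O_j$ near $m_{j+1}$. Its images under $\varphi$ and $\varphi_{j+1}$ are Lagrangian sections through the same orbit $O_j'$. They therefore differ by the time-one flow $\Xi$ of a smooth function of $F'$.

Regular fibres meet an Eliasson ball in connected sets, so $\varphi=\Xi\circ\varphi_{j+1}$ on the regular fibres near $m_{j+1}$. Thus $\varphi$ extends across $m_{j+1}$ and $O_{j+1}$. By induction it extends across the whole fibre, and so does its inverse.

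*Gluing.* Over $B\setminus S$, local isomorphisms exist by the action-angle theorem and its toric version at the boundary. Hence the isomorphisms sending each $m_j$ to $m_j'$ form a torsor under the sheaf $\mathcal G$ on $B$ of automorphisms of $F$ that fix all pinch points.

Sending $f$ to the time-one flow of $f\circ F$ gives an exact sequence
$$0\to\mathcal P\to C^\infty_B\to\mathcal G\to0 .$$
Surjectivity is standard away from $S$ [Du, LT]. At a point of $S$, an automorphism in $\mathcal G$ preserves $O_1$. It therefore agrees with such a flow on a Lagrangian section through $O_1$, hence on the regular fibres, hence everywhere.

The kernel $\mathcal P$ is locally constant on $B\setminus S$. Its sections on a small disc $D_c$ about $c\in S$ are $\mathbb R+2\pi\mathbb ZI$. The obstruction to a global isomorphism lies in $H^1(B,\mathcal G)=H^2(B,\mathcal P)$.

The sheaf $\mathcal P$ is conic on each $D_c$, so it has no higher cohomology there. The planar surface $B\setminus S$ has the homotopy type of a graph, so $H^2(B\setminus S,\mathcal P)=0$. Loops around the points of $S$ form part of a free basis of its fundamental group. Hence
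$$H^1(B\setminus S,\mathcal P)\to\bigoplus_{c\in S}H^1(D_c\setminus\{c\},\mathcal P)$$
is onto. The Mayer–Vietoris sequence now gives $H^2(B,\mathcal P)=0$. ∎

## 6. Every rearrangement is isospectral: (2)⇒(3)

A fibre with $k\le2$ admits only one cyclic order. A fibre with $k\ge3$ contains two embedded Lagrangian spheres that meet transversally in one point. Each has self-intersection $-2$, so
$$k\ge3\ \Longrightarrow\ H_2(M;\mathbb R)\text{ contains a negative definite plane.}\tag{6.1}$$
This is impossible in the cotangent bundle of a surface. So we may work with Toeplitz operators on a compact $M$. We may also assume that $\hbar$ is small, taking $W_\hbar=1$ otherwise.

By Proposition 8, it suffices to apply the following statement to one fibre at a time.

**Proposition 9.** *Let $0\in S$, and let $\pi$ be a permutation of the indices of its pinch points. There are unitaries $W_\hbar$ such that $W_\hbar PW_\hbar^*$ is a quantum system with an almost-toric symbol $F'$ having the following properties:*

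- *$F'=F$ outside a small neighbourhood of $F^{-1}(0)$;*
- *$F'$ has the same $B$, $S$ and $\Lambda$ as $F$;*
- *the necklace of $F'$ at $0$ is $([z_{\pi(1)}],\dots,[z_{\pi(k)}])$.*

In the proof, $D$ is a small open disc about $0$, and $(x,y)$ are the coordinates of $\mathbb R^2$.

### Step 1. Normalization

Let $\psi$ be a unit eigenvector with eigenvalue $\lambda\in D$. Apply to $U_j\psi$ the Weyl quantization of a rotation-invariant cutoff. This operator commutes with $\hat q_1$. The result is an $O(\hbar^\infty)$ quasimode of $\hat q_1$ for the value $\zeta_j^1(\lambda)$, the first component of $\zeta_j(\lambda)$. By Lemma 4, its norm is at least $\hbar^N$. Hence
$$\zeta^1_j(\lambda)\in\hbar\mathbb Z+O(\hbar^\infty).\tag{6.2}$$
Apply Lemma 5 to $\exp(2\pi i(\zeta_j^1-\zeta_1^1)/\hbar)$. It gives $\zeta_j^1-\zeta_1^1=\hbar\nu_j+O(\hbar^\infty)$, with $\nu_j\in\mathbb Z$ and $\nu_1=0$.

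Extend the germ $\zeta_1$ to diffeomorphisms $\Psi(\cdot\,;\hbar)$ of $\mathbb R^2$ that have an expansion in $\hbar$. Unitaries that work for $\Psi(P;\hbar)$ also work for $P$. So we may assume
$$P=(\hat J,\hat H),\qquad F=(J,H),\qquad I=x,\qquad G_j=(q_1-\hbar\nu_j,\ h_j(q;\hbar)).$$

We claim that all $\nu_j$ vanish. By (S6), $J_1(m_j)=-\nu_j$. Integrate the identity in (S6) over $O_j\cong S^1\times\mathbb R$, parametrized by the flows of $J$ and $H$. The first term integrates to zero, and the second to $\pm2\pi(\nu_{j+1}-\nu_j)$.

The right side integrates to a multiple of $c_1(M)$ evaluated on the Lagrangian sphere $\overline{O_j}$. This is zero, because $TM$ restricts there to the complexification of a real bundle. The claim follows.

Finally, by (6.2), we can change the eigenvalues of $\hat J$ by $O(\hbar^\infty)$ so that every joint eigenvalue in $D$ has $x\in\hbar\mathbb Z$ exactly. This does not affect the statement to be proved.

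### Step 2. The classical surgery

In each Eliasson chart let
$$N_j=\big\{\,\big||u|^2-|v|^2\big|\le\delta\,\big\}\cap F^{-1}(D),$$
with the same small $\delta$ for all $j$. For small $D$, the rest of $F^{-1}(D)$ consists of tubes $C_j$ joining $N_j$ to $N_{j+1}$. The flow of $H$ crosses $C_j$ in a smooth time $\tau_j(x,y)>0$.

Let $s\in[0,1]$ be the elapsed time divided by $\tau_j$. Then $(x,y,s)$ are coordinates on $C_j/S^1$. The reduced area form on $\{J=x\}/S^1$ is $d\eta_j\wedge ds$, where
$$\eta_j(x,y)=\int_0^y\tau_j(x,y')\,dy'.$$

*A new Hamiltonian $H^\flat$ near $F^{-1}(0)$.* Write $z_j^{-1}z_{\pi(j)}(x,y)=(x,Y_j(x,y))$. On $N_j$ define $H^\flat$ by $H=Y_j(J,H^\flat)$. Equivalently,
$$z_{\pi(j)}(J,H^\flat)=q.$$

On $C_j$ put $\eta^-=\eta_j(x,Y_j)$ and $\eta^+=\eta_j(x,Y_{j+1})$. Choose cutoffs $\chi_-,\chi_+:[0,1]\to[0,1]$ with disjoint supports, equal to $1$ near $s=0$ and $s=1$ respectively, and each of integral $\kappa$. Set
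$$\tilde\eta_j(x,y,s)=\chi_-\eta^-+\chi_+\eta^++(1-\chi_--\chi_+)\,\frac{\eta_j-\kappa\eta^--\kappa\eta^+}{1-2\kappa}.$$
Then $\int_0^1\tilde\eta_j\,ds=\eta_j$ and $\tilde\eta_j(0,0,s)=0$. For small $\kappa$ we also have $\partial_y\tilde\eta_j>0$ near $(x,y)=0$. Define $H^\flat$ on $C_j$ by
$$\eta_j(J,H)=\tilde\eta_j(J,H^\flat,s).$$
These definitions fit together into a smooth $S^1$-invariant function.

For $c=(x,y)$ near $0$, consider the signed reduced area between the curves $\{H=y\}$ and $\{H^\flat=y\}$ in $\{J=x\}/S^1$. Each $C_j$ contributes zero. The piece $N_j$ contributes $\mathfrak a(z_{\pi(j)}(c))-\mathfrak a(z_j(c))$. Here $\mathfrak a(\zeta)$ is the signed reduced area of the model region
$$q_1=\zeta^1,\qquad q_2\text{ between }0\text{ and }\zeta^2,\qquad\big||u|^2-|v|^2\big|\le\delta .$$
Since $\pi$ is a permutation, the total signed area is zero.

*Cutting off.* Put $H^\sharp=H+\chi(F)(H^\flat-H)$. Here $0\le\chi\le1$ has small support and equals $1$ near $0$. Using a logarithmic cutoff, we can make $\sup|c|\,|d\chi(c)|$ as small as we like.

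The function $H^\sharp$ depends only on $(x,y)$ on $N_j$, and on $(x,y,s)$ on $C_j$. Since $H^\flat-H=O(|F|)$, our choice of $\chi$ gives $\partial_yH^\sharp>0$. So $(J,H^\sharp)$ has the same critical points as $F$, of the same types. Its fibres over $D$ are connected: modulo $S^1$, they are closed curves running once through each $N_j$ and $C_j$.

*Restoring the lattice.* Let $a(x,y)$ be the reduced area of $\{J=x,\ H\le y\}\cap F^{-1}(D)$, and define $a^\sharp$ likewise from $H^\sharp$. These functions agree near $\partial D$. By the area computation above, they also agree near $0$. On $D\setminus\{0\}$ their $y$-derivatives are the periods of the reduced flows, which are smooth and positive.

Define $g$ by $a(x,g(x,y))=a^\sharp(x,y)$. Then $g=y$ near $0$ and near $\partial D$. Every point of $D\setminus\{0\}$ is joined to $\partial D$ by a vertical segment avoiding $0$. Integrating the periods along such segments shows that $g$ is smooth, with $\partial_yg>0$. Put
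$$H'=g(J,H^\sharp),\qquad F'=(J,H').$$

The systems $F$ and $F'$ have the same reduced periods. Locally, each period lattice is spanned by $dx$ and the differential of an action whose $y$-derivative is the reduced period divided by $2\pi$. The lattices agree near $\partial D$, and hence, by continuation along the vertical segments, on $D\setminus\{0\}$.

So $F'$ has the three required properties. Fix a closed disc $K\subset D$ about $0$ such that $H'-H$ is supported in $F^{-1}(\operatorname{int}K)$. Then $F'^{-1}(K)=F^{-1}(K)$.

### Step 3. A quantization with the same traces

Let $\Pi_n$ be the spectral projector of $P$ on $D\cap\{x=\hbar n\}$, and let $\Pi=\sum\Pi_n$. For a Toeplitz operator $Q$ microsupported in $F^{-1}(K)$, put $\langle Q\rangle=\sum_n\Pi_nQ\Pi_n$. This operator commutes exactly with $\hat J$ and $\Pi$, and
$$\langle Q\rangle=\frac1{2\pi}\int_0^{2\pi}e^{it\hat J/\hbar}Qe^{-it\hat J/\hbar}\,dt+O(\hbar^\infty).$$
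By Egorov's theorem it is a Toeplitz operator, whose principal symbol is the average of that of $Q$. It equals $Q$ microlocally on any invariant open set where $Q$ commutes with $\hat J$.

Choose a self-adjoint $Q$ with principal symbol $H'-H$ that equals $U_j^*(h_{\pi(j)}-h_j)(\hat q;\hbar)U_j$ near each $m_j$. Then
$$P'=(\hat J,\ \hat H+\langle Q\rangle)$$
is a quantum system with symbol $F'$. Its eigenvalues in $D$ have $x\in\hbar\mathbb Z$, and near the origin
$$U_jP'U_j^*=G_{\pi(j)}(\hat q;\hbar).\tag{6.3}$$

By (S1), there are distributions $\Delta_l$ supported in $K$ with
$$\operatorname{Tr}f(P')-\operatorname{Tr}f(P)\sim(2\pi\hbar)^{-2}\sum_l\hbar^l\int f\,\Delta_l\,dx\,dy .$$
We claim that they are smooth. Put $X_j=U_j^*XU_j$, with the same cutoff $X$ of small support for all $j$. By (6.3), the sum $\sum_j\operatorname{Tr}(X_jf(P))$ has the same expansion for $P$ and $P'$. The operator $1-\sum X_j$ vanishes microlocally near the pinch points. Elsewhere over $D$, the maps $F$ and $F'$ are submersions, so this operator contributes smooth densities. This proves the claim.

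We have $\Delta_0=0$ because $\Lambda=\Lambda'$. Taking $f$ to depend only on $x$ near $B$ gives $\int\Delta_l\,dy=0$ for every $x$.

Choose an invariant function $\chi_0\ge0$ on $F^{-1}(D)$ that vanishes near the pinch points and is positive somewhere on each fibre of $F'$. The push-forward by $F'$ of $\chi_0$ times Liouville measure has a smooth density $\varrho>0$. Let $b$ be smooth and supported in $K$, and let $l\ge1$. Add to $Q$ a self-adjoint operator with symbol $\hbar^l\chi_0\,b(F')$. This preserves (6.3) and $\Delta_0,\dots,\Delta_{l-1}$, and replaces $\Delta_l$ by $\Delta_l-\partial_y(\varrho b)$.

The function $b=\varrho^{-1}\int_{-\infty}^y\Delta_l$ is supported in $K$ and removes $\Delta_l$. By induction and Borel summation, we can therefore arrange that
$$\operatorname{Tr}f(P')=\operatorname{Tr}f(P)+O(\hbar^\infty)\quad\text{for all }f\in C_c^\infty(\mathbb R^2).\tag{6.4}$$

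### Step 4. Eigenvalues away from $0$

Call a point *good* if, in some neighbourhood of it, every eigenvalue of $P$ is within $O(\hbar^\infty)$ of $\Sigma'$. Points outside $K$ are good, since the corresponding eigenvectors of $P$ are quasimodes of $P'$.

Take a small rectangle $V\subset D\setminus\{0\}$ on which (S4) holds for both systems. Choose the basis of $\Lambda$ so that $d\mathcal A_0^1=dx$. Lemma 5, applied to $\exp(2\pi i(\mathcal A^1-x)/\hbar)$, allows us to take $\mathcal A^1=x$. We do the same for $P'$, and choose both second components increasing in $y$.

For $f\in C_c^\infty(V)$, Poisson summation gives
$$\operatorname{Tr}f(P)=\hbar^{-2}\int f\,\partial_y\mathcal A^2\,dx\,dy+O(\hbar^\infty),$$
and likewise for $P'$. By (6.4), the difference $\mathcal A'^2-\mathcal A^2$ depends only on $x$, modulo $O(\hbar^\infty)$.

Suppose $(x_0,y_0)\in V$ is good. For each $x\in\hbar\mathbb Z$ near $x_0$, the system $P$ has an eigenvalue $(x,y)$ near this point. So $(\mathcal A'^2-\mathcal A^2)(x)\in\hbar\mathbb Z+O(\hbar^\infty)$. It follows that every point of $V$ with abscissa $x_0$ is good.

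Following vertical segments from $D\setminus K$, we conclude that every point of $D\setminus\{0\}$ is good.

### Step 5. Eigenvalues near $0$

We derive the form of the singular Bohr–Sommerfeld rule that we need, by the method of [V1].

For $\zeta=(\hbar n,\hbar\mu)$ with $n\in\mathbb Z$ and $\mu\in\mathbb R$, the locally integrable function $e_\zeta=r^{-1+i\mu}e^{in\vartheta}$ solves $(\hat q-\zeta)e_\zeta=0$. In polar coordinates $v=\rho e^{i\phi}$, its semiclassical Fourier transform is $\mathcal Fe_\zeta=T(\zeta)\,\check e_\zeta$, where
$$\check e_\zeta=\rho^{-1-i\mu}e^{in\phi},\qquad T(\zeta)=i^{-|n|}(2\hbar)^{i\mu}\,\frac{\Gamma\big(\frac{1+|n|+i\mu}2\big)}{\Gamma\big(\frac{1+|n|-i\mu}2\big)}.$$

**Lemma 10.** *There are a disc $D_0$ about $0$ and a phase factor $w$ near $\overline{D_0}$ with the following property. For families $\lambda=(x,y)\in D_0$ with $x\in\hbar\mathbb Z$,*
$$\operatorname{dist}(\lambda,\Sigma)=O(\hbar^\infty)\iff w(\lambda)=\prod_jT(\zeta_j(\lambda))+O(\hbar^\infty).$$

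*Proof.* Cover $F^{-1}(D_0)$ by Eliasson balls and by tubes joining consecutive balls.

On the $j$-th ball, $\psi_j=U_j^*e_{\zeta_j(\lambda)}$ is a solution, and every solution is a multiple of it. To see this, subtract the multiple that matches at one outgoing point. The difference vanishes by (S3) if the limiting fibre is regular, and by the proof of Lemma 4(a) if it is singular.

Since $\psi_j$ is single-valued around the circle orbits, it extends uniquely along the $j$-th tube. At the far end it equals
$$w_j(\lambda)\,U_{j+1}^*\mathcal F^{-1}\check e_{\zeta_{j+1}(\lambda)}=w_j(\lambda)\,T(\zeta_{j+1}(\lambda))^{-1}\psi_{j+1}$$
for some coefficient $w_j(\lambda)$.

This coefficient can be computed along a fixed arc in $O_j$. Choose branches of $\vartheta$ and $\phi$ near its ends. There $e_\zeta$ and $\check e_\zeta$ are elliptic WKB families, smooth in the real parameter $\zeta$, including at $\zeta=0$. By (S3), $w_j$ is a phase factor on a full neighbourhood of $0$. Put $w=\prod w_j$.

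The holonomy around the chain is $w/\prod_jT(\zeta_j)$. If it equals $1+O(\hbar^\infty)$, the local solutions glue to an $O(\hbar^\infty)$ quasimode of norm at least $\hbar^N$. The spectral theorem then gives $\operatorname{dist}(\lambda,\Sigma)=O(\hbar^\infty)$.

Conversely, a unit eigenvector with eigenvalue $\lambda+O(\hbar^\infty)$ is a global solution. By Lemma 4(a), its coefficient on $\psi_1$ has modulus at least $\hbar^N$. So the holonomy is $1+O(\hbar^\infty)$. ∎

The lemma also applies to $P'$, with a phase factor $w'$. By (6.3), the product $\prod_jT(\zeta_j)$ is the same for both systems, since its factors are only permuted.

Step 4 therefore gives $w'/w=1+O(\hbar^\infty)$ on $\Sigma$, locally uniformly in $D_0\setminus\{0\}$. Let $\Phi$ be the phase of $w'/w$. By Lemma 5, $d\Phi/2\pi$ is a single-valued section of $\Lambda$. So $\Phi=2\pi\ell x+\text{const}$, with $\ell\in\mathbb Z$.

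The factor $e^{2\pi i\ell x/\hbar}$ equals $1$ when $x\in\hbar\mathbb Z$, so we may remove it. By Lemma 5 again, the coefficients of the remaining amplitude are constant on $D_0\setminus\{0\}$. By continuity they are constant on $D_0$. Thus $w'/w=1+O(\hbar^\infty)$ on $D_0\cap\{x\in\hbar\mathbb Z\}$, uniformly near $0$. By Lemma 10, the point $0$ is good.

### Step 6. Exact isospectrality

Both systems commute with $\Pi$, and they coincide on $\ker\Pi$. By Lemma 4(b), the eigenvalues of $P$ on $\operatorname{ran}\Pi$ are simple, and are $\hbar^N$-separated from each other and from the rest of $\Sigma$.

By Steps 4 and 5, each of them is within $O(\hbar^\infty)$ of an eigenvalue of $P'$. By separation, these eigenvalues of $P'$ are distinct and do not come from $\ker\Pi$. Counting dimensions, they are all the eigenvalues of $P'$ on $\operatorname{ran}\Pi$.

Let $W_\hbar$ be the identity on $\ker\Pi$. On $\operatorname{ran}\Pi$, let it map an orthonormal eigenbasis of $P$ to the corresponding eigenbasis of $P'$. Then
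$$W_\hbar PW_\hbar^*=P'+O(\hbar^\infty)$$
in norm. So $W_\hbar PW_\hbar^*$ is a commuting pair of Toeplitz operators with symbol $F'$. This proves Proposition 9 and completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** By Theorem 1 and Propositions 8 and 9, the isomorphism classes sharing the spectrum of $P$ correspond bijectively to the ways of arranging the Eliasson series at each $c\in S$ into a necklace.

A multiset of $k$ elements forms at most $(k-1)!$ necklaces. It forms exactly one if and only if at least $k-1$ of its elements coincide. The last assertion follows from (6.1). ∎

**Corollary 3.** We use the existence part of the classification in [PPT]: every marked semitoric polygon is realized by a semitoric system, and the transition series $[z_{j+1}z_j^{-1}]$, for $1\le j<k$, can be prescribed freely.

Take the polygon with vertices
$$(-1,0),\quad(1,0),\quad(1,1),\quad(0,k+1),\quad(-1,k+1).$$
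Mark the point $(0,1)$ with multiplicity $k$ and an upward cut. We obtain a compact semitoric system $(J,H)$ with a single focus-focus fibre, which has $k$ pinch points.

*Quantization.* The circle action has fixed spheres at $J=\pm1$ and $k$ isolated fixed points at $J=0$, and it is free elsewhere. By Morse–Bott theory, $H_2(M;\mathbb Z)$ is generated by the minimal sphere and by gradient spheres. Their areas are $2\pi(k+1)$, $2\pi$ or $4\pi$. So $M$ is prequantizable.

By Karshon [Ka], $M$ has an invariant compatible Kähler structure. The Kostant–Souriau operator of $J$ is then a Toeplitz operator with symbol $J$, and it commutes with the Toeplitz operator of the invariant function $H$. Proposition 9 gives a unitarily equivalent quantum system for each of the $(k-1)!$ cyclic orders. Here $J$ is unchanged by the surgery of Step 2, so all the symbols are semitoric.

*Distinguishing the symbols.* We use an invariant of Bolsinov and Izosimov [BI]. For $t\in\mathbb R^2$, the determinant of the Hessian of $t\cdot F$ at $m_j$ is a constant multiple of $|A_j^Tt|^4$. It therefore defines a conformal structure on $\mathbb R^2$, that is, a point $p_j$ of the hyperbolic plane. Choose the linear terms of the transition series so that the mutual distances of the $p_j$ are all different.

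Suppose two of our symbols satisfy $F'\circ\varphi=g\circ F$, where $\varphi$ and $g$ are diffeomorphisms. The derivative of $g$ at the focus-focus value induces a hyperbolic isometry that permutes the $p_j$. Since the distances are different and $k\ge3$, this permutation is trivial.

The map $\varphi$ preserves adjacency of pinch points, so the two cyclic orders agree up to reversal. This gives $(k-1)!/2$ pairwise inequivalent fibrations.

For an isomorphism of semitoric systems, $\varphi$ is symplectic and $g=(x,f(x,y))$ with $\partial_yf>0$. Such a map also preserves the direction of the flow along the chain, so the cyclic orders are equal. This gives $(k-1)!$ pairwise non-isomorphic semitoric systems. ∎
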